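\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}

\title{Kazhdan groups of contactomorphisms in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,\xi)$ be a closed connected cooriented contact $3$-manifold. We prove
that the identity component of its group of smooth contactomorphisms contains
a dense subgroup that is finitely generated, simple and has Kazhdan's
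property~(T). In particular every such contact manifold, tight or overtwisted,
carries a faithful minimal action of an infinite Kazhdan group.
\end{abstract}

\section{Introduction and notation}

One of the basic problems of the Zimmer program is to decide which closed
manifolds, and which geometric structures on them, admit an infinite group of
automorphisms with property~(T) (see \cite{Z1,Fi}). We consider this problem
for contact structures in dimension three. There are two classical sources of
examples. The group $Sp(4,\R)$ acts on the standard contact $3$-sphere, and
$SL(3,\R)$ acts on the manifold of contact elements of the projective plane.
In these examples the group is linear and the manifold has finite fundamental
group. We know of no others in the literature. The purpose of this paper is to
show that there is in fact no restriction on the manifold or on the contact
structure.

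\begin{defn}
A countable group is a \emph{Kazhdan group} if each of its actions by affine
isometries on a real Hilbert space has a fixed point.
\end{defn}

By the Delorme--Guichardet theorem this is equivalent to property~(T), and it
implies that the group is finitely generated (see Theorems 2.12.4 and 1.3.1 of
\cite{BHV}).

All maps between manifolds are $C^\infty$. Contact structures are cooriented,
and contactomorphisms preserve the coorientation. For a contact manifold $U$
we write $\Cont_c(U)_0$ for the group of contactomorphisms joined to the
identity by a compactly supported contact isotopy. If $(M,\xi)$ is closed we
write $\Cont(M,\xi)_0$ instead.

\begin{thm}\label{main}
Let $(M,\xi)$ be a closed connected contact $3$-manifold. Then
$\Cont(M,\xi)_0$ contains a simple Kazhdan group $\Gamma$ that is dense in the
$C^\infty$ topology.
\end{thm}

Being dense, $\Gamma$ is infinite and acts minimally on $M$. Being also
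finitely generated and simple, it is not linear over any field.

The group $\Gamma$ is generated by subgroups $G(U)$ attached to the open
subsets $U$ of $M$, and the proof has three parts. First, $M$ has an atlas
whose transition maps are built from finitely many diffeomorphisms of the
\emph{line}. Second, a map built in this way can be reproduced on $2^n$
disjoint balls at once by a word of length $O(n)$. We deduce that for one
small ball $O$ the group $G(O)$ has a fixed point in every Hilbert space
action of $\Gamma$. Third, we glue such fixed points together, first along
Legendrian graphs and then across a convex Heegaard surface.

The known results for Kazhdan groups in low dimensions point the other way.
Navas \cite{N} proved that a Kazhdan group of smooth diffeomorphisms of the
circle, which is the closed contact manifold of dimension one, is finite.
Lee and Miller \cite{LM} recently proved Zimmer's conjecture that a Kazhdan
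group of area preserving diffeomorphisms of a closed surface is finite. Their
work also shows that no group as in Theorem~\ref{main} can preserve a contact
form (Proposition~\ref{measure}). For actions on the Cantor set, Sauer and
Schesler \cite{SS} have shown that the Brin--Thompson groups $nV$ are Kazhdan
groups when $n$ is large. Their argument lets the number of coordinates tend
to infinity, whereas here the dimension is fixed.

Several of our tools are borrowed. The commutator trick \eqref{higman} goes
back to Higman \cite{H}, and the approximation of flows in Lemma~\ref{dense}
is in the manner of Anders\'en and Lempert \cite{AL}. The map of
Lemma~\ref{horse} is a contact version of the baker's map in Brin's group $2V$
\cite{Br}. The use of cocycles of least norm for commuting subgroups is in the
spirit of Shalom \cite{Sh}; large commuting families are also central in
\cite{KKN,SS}. The ultralimit and iteration in Proposition~\ref{local} adapt a
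standard argument (compare \cite{Sh,FM}).

\section{Elementary maps and local groups}

Here we recall the two theorems of contact topology that we need, and construct
the group $\Gamma$. For neighborhood theorems, isotopy extension and other
basic facts, see \cite{Ge}.

\begin{thm}[Rybicki \cite{R}]\label{ryb}
If $U$ is a connected contact manifold then $\Cont_c(U)_0$ is simple.
\end{thm}

\begin{thm}[Giroux \cite{Gi}]\label{giroux}
Let $(M,\xi)$ be a closed connected contact $3$-manifold.
\begin{description}
\item[(1)] $(M,\xi)$ is a contact branched cover of the standard contact
$S^3$, branched along a transverse link.
\item[(2)] There is a Heegaard splitting $M=H_1\cup_\Sigma H_2$ such that
$\Sigma$ is transverse to a contact vector field and each $H_i$ is a standard
neighborhood of a finite Legendrian graph. In particular, $H_i$ can be moved
into any neighborhood of that graph by a contact isotopy.
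\end{description}
\end{thm}

Part (1) is Corollaire 5 of \cite{Gi}; the contact structure on a branched
cover is due to Gonzalo \cite{Go}. Part (2) is the splitting in the proof of
Th\'eor\`eme 3 of \cite{Gi}; see also \cite{O,Sa}.

We give $\R^3$ the contact form $dz-y\,dx$, and regard $(x,y,z)$ as the line of
slope $y$ at the point $(x,z)$ of the plane. A local diffeomorphism of the plane
then induces a map that preserves the contact planes, its \emph{prolongation}.
It is defined wherever the image line is not vertical. Put
\begin{align*}
P_f(x,y,z)&=(f(x),\,y/f'(x),\,z), & L(x,y,z)&=(y,\,-x,\,z-xy),\\
\Psi_f(x,y,z)&=(x,\,f'(z)y,\,f(z)), & D(x,y,z)&=(x,\,2y,\,2z).
\end{align*}
Let $\sigma_\theta$ be the prolongation of $(x,z+\theta(x))$.

For a set $\cF\subset\Diff_c(\R)$ let $\cH(\cF)$ be the group generated by $L$,
$D$ and the $P_f,\Psi_f$ with $f\in\cF$. Let $\cH_\infty=\cH(\Diff_c(\R))$.
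Since $L^{-1}DL=(2x,y,2z)$, each of these groups contains the maps
$(2^ax,2^by,2^{a+b}z)$ with $a,b\in\Z$. In particular it contains
\[
\delta(x,y,z)=(x/2,\,y/2,\,z/4).
\]
If $\cH$ is one of these groups, an \emph{$\cH$-map} is a map between open
subsets of $\R^3$ that agrees near each point with an element of $\cH$. We call
$\cH_\infty$-maps \emph{elementary}.

\begin{lemma}\label{elem}
The following maps are elementary.
\begin{description}
\item[(1)] The prolongations of $(f(x),z)$ for a local diffeomorphism $f$, of
$(x,f(z))$ for an increasing local diffeomorphism $f$, and of
$(x,m(x)z+\theta(x))$ for $m>0$.
\item[(2)] The prolongation of an invertible affine map of the plane, on the
set where it preserves the coorientation.
\item[(3)] The polar map $(x,y,z)\mapsto(\vartheta,\,-(x^2+y^2)/2,\,z-xy/2)$,
where $\vartheta$ is a local branch of $\arg(x+iy)$.
\end{description}
\end{lemma}

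\begin{proof}
The first two cases of (1) hold because increasing germs extend to elements of
$\Diff_c(\R)$ and $L^2$ is the prolongation of $(-x,z)$. Next,
$L^{-1}P_{x+b}L=\sigma_{bx}$ and $P_f^{-1}\sigma_xP_f=\sigma_f$. Every $\theta$
is locally of the form $f+bx$ with $f'>0$, so $\sigma_\theta$ is elementary.
The prolongation of $(x,m(x)z)$ equals $\Psi_{\exp}\sigma_{\log m}\Psi_{\log}$
where $z>0$. The general case follows from $mz=m(z+b)-bm$.

Part (1) gives (2) for affine maps that preserve the vertical direction. Let
$\Lambda$ be the prolongation of $(\log x,\log z)$. For $0<y<1$ we compute
\[
\Lambda L\Lambda^{-1}(x,y,z)=\Bigl(z-x+\log y,\ \frac{y}{y-1},\ z+\log(1-y)\Bigr).
\]
Let $\hat A$ be the prolongation of $A(x,z)=(z-x,z)$. Then
$\hat A^{-1}\Lambda L\Lambda^{-1}$ has the form $(x+p(y),y,z+q(y))$, and the
contact condition says that $q'=yp'$. Such a map equals
$L^{-1}\sigma_\theta L$ with $\theta(s)=q(s)-sp(s)$. Hence $\hat A$ is elementary
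on $0<y<1$.

Now let $g$ be an affine map that sends a finite slope $y_\infty$ to the
vertical, and let $y_0\ne y_\infty$. Choose $g_1=(ax,bx+z)$ sending the slopes
$y_\infty,y_0$ to $1,1/2$. Then $g=g_2Ag_1$, where $g_2$ preserves the vertical.
This proves (2) at points of slope $y_0$.

Where $x\neq0$ the polar map is $P_f\,L\,P_{x^2/2}$, with $f$ a branch of
$\arctan$. The case $y\ne0$ reduces to this one, because $L$ rotates the
$(x,y)$-plane by a right angle and preserves $z-xy/2$.
\end{proof}

\begin{prop}\label{atlas}
Every closed connected contact $3$-manifold has a contact atlas whose transition
maps are elementary.
\end{prop}

\begin{proof}
By a \emph{tube} we mean $\{u^2+v^2<r^2\}\times\R/\ell\Z$, where $r\le\infty$,
with the form
\[
dz+\tfrac12(u\,dv-v\,du)=dz+I\,d\vartheta,\qquad I=\tfrac12(u^2+v^2).
\]
A tube has the charts $(u,v,z+uv/2)$ and, off its core, the polar charts
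$(\vartheta,-I,z)$. Their transition maps are elementary by Lemma~\ref{elem}.

The standard $S^3$ has the form $r_1^2d\vartheta_1+r_2^2d\vartheta_2$. The set
$r_1\ne0$ is a tube with $z=\vartheta_1$, $\vartheta=\vartheta_2$ and
$I=r_2^2/r_1^2$, and symmetrically so is the set $r_2\neq0$. Their polar charts
differ by the prolongation of $(x,z)\mapsto(z,x)$. This gives the atlas on
$S^3$.

Consider the link of Theorem~\ref{giroux}(1). By Bennequin's theorem \cite{Be}
it is transversely isotopic to a closed braid in the first tube. After scaling
$(u,v)$, each component is $C^1$ close to a multiple of the core. Lift a
component to $\R^3$ and apply $\sigma_x$. The result is a curve
$(a(z),b(z),z)$ of some period $\ell$, with $a'$ close to $0$ and $b$ close
to $1$.

The prolongation of $(x-a(z),z)$ takes this curve to a curve $(0,\eta(z),z)$
with $\eta>0$. It is elementary near the curve, since it is conjugate to
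$\sigma_a$ by the prolongation of $(z,-x)$, which preserves the coorientation
where $y>0$. Choose $f$ with $f'=c/\eta$, where the constant $c$ is such that
$f(z+\ell)=f(z)+\ell$. Then $\sigma_{-cx}\Psi_f$ takes the new curve to the
$z$-axis. All these maps commute with $z\mapsto z+\ell$. So each component of
the link is the core of a tube whose charts are compatible with the atlas
on $S^3$.

Pull the atlas back to $M$ away from the preimage of the link. A component of
the preimage of a punctured tube has coordinates $I$, $\vartheta'\in\R/2\pi\Z$
and $z\in\R/\ell'\Z$, with $\vartheta=k\vartheta'+\mu z$. Here $k$ is the
branching order and $\mu$ is a constant. The pulled back form is
\[
(1+\mu I)(dz+I'd\vartheta'),\qquad I'=kI/(1+\mu I).
\]
For small $r$ this is again a punctured tube, and the contact branched cover is
obtained by restoring its core. The polar charts of the new tube differ from
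the pulled back ones by prolongations of affine maps. We may therefore add its
charts to the atlas.
\end{proof}

Our convention for commutators is $[g,h]=ghg^{-1}h^{-1}$. If $u$ and $v$ are
supported in a set $O$ with $\tau(O)\cap O=\emptyset$, then
\begin{equation}\label{higman}
[u,v]=[[u,\tau],v]
=(u\tau u^{-1})\,\tau^{-1}\,(v\tau v^{-1})\,(vu\,\tau^{-1}u^{-1}v^{-1}).
\end{equation}
We use this to produce an element that is a product of smaller copies of itself.

\begin{lemma}\label{seed}
There are a closed Euclidean ball $B$ about the origin, of radius $R\ge10$ and
with interior $V$, and elements $c,c',p_1,\dots,p_m\in\cH_\infty$ such that:
\begin{description}
\item[(1)] $c$ and $c'$ are supported in the concentric ball of radius $R/10$,
and $t=[c,c']$ is a non-trivial element of $\Cont_c(V)_0$;
\item[(2)] each $p_j$ maps $B$ into $V$ and is $\frac12$-Lipschitz on $B$;
\item[(3)] $t=\prod_j p_jt^{\pm1}p_j^{-1}$.
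\end{description}
\end{lemma}

\begin{proof}
We use the compact-open $C^1$ topology. Let $\pi$ be the projection of $\R^3$
onto some of its coordinates. Call $g$ \emph{$\pi$-divisible} if it has a
sequence of factorizations $g=g_1\cdots g_k$ in $\cH_\infty$ along which
\begin{itemize}
\item the factors tend uniformly to the identity,
\item the sets $\pi(\supp g_i)$ stay in a bounded set and their diameters tend
uniformly to $0$,
\item the partial products $G_i=g_1\cdots g_i$ stay in a compact set of $C^1$
diffeomorphisms.
\end{itemize}

Let $f=id+\varphi\in\Diff_c(\R)$. Take a fine partition of unity
$\chi_1,\dots,\chi_r$ near $\supp\varphi$, and a very large $N$. Write
$\varphi=\sum\varphi_i$ by repeating the list
$\varphi\chi_1/N,\dots,\varphi\chi_r/N$ a total of $N$ times. The maps
$F_i=id+\varphi_1+\dots+\varphi_i$ are $C^2$ close to the arc of diffeomorphisms
$id+s\varphi$, $0\le s\le1$. Also $F_{i-1}^{-1}F_i$ is $C^2$ close to the identity
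and supported in $\supp\varphi_i$. Hence $P_f$, $L^{-1}P_fL$ and $\Psi_f$ are
$x$-, $y$- and $z$-divisible respectively.

Given factorizations of $g$ and $h$ with partial products $G_i$ and $H_j$, we
have
\begin{equation}\label{expand}
[g,h]=\prod_{i\text{ decreasing}}\ \prod_{j\text{ increasing}}
W_{ij}[g_i,h_j]W_{ij}^{-1},\qquad W_{ij}=G_{i-1}H_{j-1}.
\end{equation}
The partial products of \eqref{expand} are
$[g,h][G_i,h]^{-1}G_{i-1}[g_i,H_j]G_{i-1}^{-1}$. The support of $[g_i,h_j]$ lies
in $J\cup g_i(J)\cup h_j(J)$, where $J=\supp g_i\cap\supp h_j$. It follows that
$d=[P_f,L^{-1}P_gL]$ is $(x,y)$-divisible for all $f,g\in\Diff_c(\R)$. Here we use
that all the maps involved commute with $z$-translations, and so descend to the
$(x,y)$-plane. A second application of \eqref{expand} shows that
$c=[d,\Psi_h]$ is $(x,y,z)$-divisible for all $h\in\Diff_c(\R)$.

We can arrange that $c\ne id$. A map that commutes with every $L^{-1}P_gL$
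preserves their supports and hence preserves $y$. A non-trivial $P_f$ does not,
so we may take $d\ne id$. If $d$ commuted with every $\Psi_h$, it would preserve
$z$ as well as $dz-y\,dx$. It would then be a compactly supported map of the
$(x,y)$-plane preserving $y\,dx$. Such a map commutes with the flow of
$y\partial_y$, and so is the identity.

Maps of the form $(x+a,y+b,z+bx+a')$ will be called \emph{translations}. On any
bounded set they agree with elements of $\cH_\infty$. Using a translation and a
power of $\delta$, choose a conjugate $c'$ of $c$ supported in a ball that $c$
displaces. Then $t=[c,c']\ne id$. An isotopy from $h$ to the identity gives a
compactly supported contact isotopy from $t$ to the identity.

By \eqref{expand}, for each $\epsilon>0$ the map $t$ is a product of commutators
$[u,v]$ in $\cH_\infty$, where $u$ and $v$ are $\sqrt2$-Lipschitz and
$\supp u\cup\supp v$ has diameter less than $\epsilon$. These supports lie in a
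compact set $Z$ independent of $\epsilon$. Choose $R$ so that (1) holds and $Z$
lies in the ball of radius $R/10$.

Let $O$ be a ball displaced by $t$. For $q\in Z$ let $A_q$ be $\delta^k$ followed
by the translation that takes the image of the center of $O$ to $q$. Fix $k$ so
large that each $A_q$ is $\frac14$-Lipschitz and maps $B$ to within distance $1$
of $q$. Then fix $\epsilon<1$ such that each $A_q(O)$ contains the
$\epsilon$-ball about $q$. Apply \eqref{higman} to each non-trivial $[u,v]$, with
$\tau=A_qtA_q^{-1}$ and $q\in\supp u$. This gives (3), where each $p_j$ agrees on
$B$ with one of $A_q$, $uA_q$, $vA_q$, $vuA_q$. These maps satisfy (2).
\end{proof}

We now fix the data for the rest of the construction. For $f\in\Diff_c(\R)$
write $f_j(s)=2^{-j}f(2^js)$. Fix an odd diffeomorphism $e$ supported in
$(-4,4)$, with $\frac12\le e'\le2$ and $e(s)=2s$ on $[-1,1]$. Define the
hodograph map
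\begin{equation}\label{kappa}
\kappa(x,y,z)=(\vartheta,\ -x\cos\vartheta-z\sin\vartheta,\
z\cos\vartheta-x\sin\vartheta),\qquad\vartheta=\arctan y.
\end{equation}
It is an elementary embedding, being $P_{\arctan}L$ followed by the prolongation
of $(x,z\cos x)$.

We only use finite sets $\cF$ that are closed under $f(s)\mapsto-f(-s)$ and whose
elements are supported in $(-1,1)$ and satisfy $\frac12\le f'\le2$. Every finite
subset of $\cH_\infty$ lies in $\cH(\cF)$ for such an $\cF$. Indeed, conjugation
by $\delta^j$ takes $P_f$ and $\Psi_f$ to $P_{f_j}$ and $\Psi_{f_{2j}}$, and a
diffeomorphism supported in $(-1,1)$ is a product of $C^1$ small ones. By
compactness we may choose $\cF$ so large that $\cH=\cH(\cF)$ has the following
properties.
\begin{description}
\item[(a)] $\cH$ contains $c$, $c'$ and the $p_j$, and $M$ has a finite atlas
whose transition maps are $\cH$-maps.
\item[(b)] On a ball slightly larger than $B$, the map $\kappa$ and the
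translations by the vectors $(\pi/2,0,0)$, $(0,0,1)$ and $(4,0,-1)$ are
$\cH$-maps.
\item[(c)] $e_2\in\cF$, and the time $1/100$ and time $\sqrt2/100$ maps of
$\partial_s$ and of $s^2\partial_s$ agree on $[-\frac12,\frac12]$ with elements of
the group generated by $\cF$.
\item[(d)] Near the origin, $L$ agrees with a product of $\cH$-conjugates of maps
$P_f^{\pm1}$ with $f\in\cF$.
\end{description}
For (d), put $\sigma=\sigma_{x^2/2}$. Then $L^{-1}=\sigma(L^{-1}\sigma L)\sigma$,
and near the origin $\sigma=\sigma_x^{-1}P_f^{-1}\sigma_xP_f$ with
$f(s)=s+s^2/2$.

The atlas in (a) lets us speak of $\cH$-maps between open subsets of $\R^3$ and
of $M$.

\begin{defn}
For an open subset $U$ of $\R^3$ or of $M$, let $G(U)\subset\Cont_c(U)_0$ be the
group generated by the maps $\iota t\iota^{-1}$, extended by the identity, where
$\iota$ is an $\cH$-embedding of a neighborhood of $B$ into $U$. Put $G=G(\R^3)$
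and $\Gamma=G(M)$.
\end{defn}

An $\cH$-embedding $p$ of $U$ conjugates $G(U)$ to $G(p(U))$. Iterating
Lemma~\ref{seed}(3) shows that $G(U)$ is generated by those $\iota t\iota^{-1}$
for which $\iota(B)$ is as small as we please. We obtain the \emph{fragmentation
property}:
\[
G\Bigl(\bigcup_iU_i\Bigr)\text{ is generated by the groups }G(U_i).
\]
If $U\subset\R^3$, the same iteration shows that it is enough to use embeddings
$\iota\in\cH$. Thus $G$ is the normal closure of $t$ in $\cH$, and $G$ and
$\Gamma$ are countable.

\begin{lemma}\label{dense}
Every element of $\Cont_c(U)_0$ is a limit of elements of $G(U)$ in the
compact-open $C^\infty$ topology. Moreover $G(U)$ is perfect.
\end{lemma}

\begin{proof}
A function $H$ on $\R^3$ determines the contact vector field
\[
X_H=-H_y\partial_x+(H_x+yH_z)\partial_y+(H-yH_y)\partial_z,
\]
and the Lie bracket corresponds to $\{H,K\}=X_HK-H_zK$. Let $\mathfrak h$ be the
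set of $H$ with the following property: each map of the local flow of $X_H$ is a
$C^\infty$ limit of elements of $\cH$ on compact subsets of its domain. By the
product formulas for the flows of sums and brackets, $\mathfrak h$ is a closed Lie
subalgebra of $C^\infty(\R^3)$.

By (c), the flows of $\partial_s$ and $s^2\partial_s$ agree on
$[-\frac14,\frac14]$ with elements of $\langle\cF\rangle$ for a dense set of small
times. Under $P$ and $\Psi$ these flows give those of $-y$, $-x^2y$ and $z^2$.
Conjugation by $\delta^{-1}$ rescales time in these three flows and enlarges the
region of agreement. Hence $\mathfrak h$ contains $y$, $x^2y$ and $z^2$.
Conjugating by $L$, it also contains $x$ and $xy^2$.

It therefore contains $x^2$ and $y^2$. These generate $\mathfrak{sl}_2$, which acts
irreducibly on the forms of each degree in $x,y$. Since $\{x,y\}=1$ and
$\{x^3,x^{k-1}y\}=3x^{k+1}$, all polynomials $Q(x,y)$ lie in $\mathfrak h$. Next,
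$\{x,z^2\}=2xz$, and $\{xz,z^kQ\}$ equals $z^{k+1}Q_y$ up to terms of lower degree
in $z$. So $\mathfrak h$ contains all polynomials, and hence all functions. It
follows that each element of $\Cont_c(\R^3)_0$ is a limit of elements of $\cH$.

We may assume that $U$ is connected. Let $\phi\in\Cont_c(U_0)_0$, where
$U_0\subset U$ lies in a chart. If $\iota(B)$ is small, it either misses
$\supp\phi$ or lies in $U_0$. In the second case $\phi\iota$ is a limit of
$\cH$-embeddings into $U_0$. So $\phi$ normalizes the closure of $G(U)$. Such
$\phi$ generate $\Cont_c(U)_0$, and the approximation also shows that $G(U)$ is
non-trivial. The first assertion now follows from Theorem~\ref{ryb}.

Let $O$ be the ball of radius $R/10$. Choose $\tau,\tau'\in G(V)$ such that $O$,
$\tau(O)$ and $\tau'(O)$ are pairwise disjoint. Then $t=[[c,\tau],[c',\tau']]$.
Since $c$ and $c'$ normalize $G(V)$, this exhibits $t$ as a commutator in $G(V)$.
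Hence each generator of $G(U)$ is a commutator in $G(U)$.
\end{proof}

\begin{lemma}\label{extend}
Let $U\subset\R^3$ be an open neighborhood of $0$ that is invariant under
$(sx,sy,s^2z)$ for $0<s\le1$. Let $p\colon U\to\R^3$ be an $\cH$-embedding. Then on
each compact set $C\subset U$ the map $p$ agrees with an element of $G$.
\end{lemma}

\begin{proof}
Suppose first that $p$ agrees with some $g\in G$ on a neighborhood $O$ of $0$. By
Lemma~\ref{dense} there is $\tau\in G(U)$ with $\tau(C)\subset O$. Then
$(p\tau^{-1}p^{-1})g\tau\in G$ agrees with $p$ on $C$. If $U=\R^3$, this argument
works for any non-empty open set $O$.

The elements of $\cH$ that agree on each compact set with an element of $G$ form
a normal subgroup of $\cH$. By the first paragraph it contains $P_f$ and $\Psi_f$
for $f\in\cF$, since these are the identity on an open set. It then contains $D$,
which equals $\Psi_{e_2}$ near $0$, and it contains $L$ by (d). So it is all of
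$\cH$, and the supposition of the first paragraph always holds.
\end{proof}

\section{The proof of Theorem~\ref{main}}

In this section an \emph{action} is an action by affine isometries on a real
Hilbert space $E$. For a finite set $F$ of group elements and $v\in E$, put
$d_F(v)=\max_{g\in F}\|gv-v\|$.

\begin{prop}\label{almost}
There is a finitely generated group $K$ with $G(V)\subset K\subset G$ such that
$\inf_vd_F(v)=0$ for every action of $K$ and every finite set $F\subset G(V)$.
\end{prop}

The next two lemmas supply generators for $K$, and the third records what short
words in these generators can do.

\begin{lemma}\label{horse}
For $i=0,1$ let $B_i=[-1,2]\times[-1,1]\times[i-\frac14,i+\frac12]$. There is
$\beta\in G$ such that
\[
\beta(x,y,z)=(x/4+i,\ 16y,\ 4(z-i))\quad\text{on }B_i.
\]
\end{lemma}

\begin{proof}
Let $T$ be the translation by $(4,0,-1)$. By Lemma~\ref{extend} some $k\in G$
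agrees with $T$ on $B_1$. The box $B_0$ can be slid arbitrarily far in the negative
$z$-direction without meeting $B_1\cup T(B_1)$. By Lemma~\ref{dense} there is
$\tau\in G$ that fixes $B_1\cup T(B_1)$ pointwise and moves $B_0$ off $\supp k$.
Then $\tau^{-1}k\tau$ is the identity on $B_0$ and is $T$ on $B_1$. Follow it by an
element of $G$ that agrees with $(x/4,16y,4z)$ on $B$.
\end{proof}

For $f\in\cF\cup\{e\}$, the maps $P_f$ and $\Psi_f$ preserve the unbounded set
\[
\Pi=[-4,4]\times\R\times[-4,4].
\]
Long words in these maps pass through very large slopes. The map $\kappa$ lets us
follow them inside a compact set.

\begin{lemma}\label{hodo}
Let $g$ be $P_f$ or $\Psi_f$ with $f\in\cF\cup\{e\}$. There is $\bar g\in G$ such
that $\bar g\kappa=\kappa g$ on $\Pi$.
\end{lemma}

\begin{proof}
Let $\vartheta$ range over all of $\R$ in \eqref{kappa}. This identifies $\R^3$
with the space of pairs consisting of a point $(x,z)$ of the plane and a real
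angle $\vartheta$. Rotation of the plane by $\pi/2$ becomes the translation $T$ by
$(\pi/2,0,0)$. The planar diffeomorphism underlying $g$ acts on such pairs,
keeping the angles in $\frac\pi2\Z$ fixed. This gives a diffeomorphism $g^*$ of
$\R^3$ with $g^*\kappa=\kappa g$.

Let $U$ be the set where $|\vartheta|<2$ and $x^2+z^2<36$. It is a round cylinder
in $\R^3$ as in Lemma~\ref{extend}, and it contains the compact closure of
$\kappa(\Pi)$. At a point of $U$ choose $j\in\{0,\pm1\}$ with
$|\vartheta-j\pi/2|\le\pi/4$. Near that point
\[
g^*=T^j\kappa\,g'\,\kappa^{-1}T^{-j},
\]
where $g'$ is the prolongation of the conjugate of the planar map by the
corresponding rotation. So $g'$ is again $P_{f}$ or $\Psi_{f}$ for some
$f\in\cF\cup\{e\}$, and it lies in $\cH$. It changes slopes by a factor of at
most $2$, so $\kappa$ is used here only near
$[-6,6]\times[-2,2]\times[-6,6]\subset V$. By (b), $g^*|_U$ is an $\cH$-embedding,
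and Lemma~\ref{extend} applies.
\end{proof}

Let $\gamma_i(x,y,z)=(x/2,y/2,z/4+i)$ for $i=0,1$. Both maps send $B$ into itself.
We define $K\subset G$ to be the group generated by
\begin{itemize}
\item $t$ and $\beta$,
\item the finitely many elements $\bar g$ of Lemma~\ref{hodo},
\item five elements that agree on $B$ with $L$, $D$, $\kappa$, $\gamma_0$ and
$\gamma_1$ respectively.
\end{itemize}
The last five exist by Lemma~\ref{extend}. For $w\in\{0,1\}^n$ put
$\iota_w=\gamma_{w_1}\cdots\gamma_{w_n}\gamma_0^{4n}$, so that
\[
\iota_w(x,y,z)=(2^{-5n}x,\ 2^{-5n}y,\ 2^{-10n}z+z_w),\qquad
z_w=\sum_{j=1}^n4^{1-j}w_j.
\]
On $B$ each $\iota_w$ agrees with an element $\bar\iota_w$ of $K$. Distinct $z_w$
are at least $4^{-n}$ apart, so for large $n$ the $2^n$ sets $\iota_w(B)$ are
pairwise disjoint.

\begin{lemma}\label{copy}
Let $h\in\cH$ and let $C\subset\R^3$ be compact. For all large $n$ there is
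$k\in K$, of word length $O(n)$, such that
\[
k\,\iota_w=\iota_w\,h\quad\text{on $C$, for all }w\in\{0,1\}^n.
\]
The implied constant depends on $h$ and $C$.
\end{lemma}

\begin{proof}
The $h$ for which this holds for every $C$ form a group, so it is enough to treat
the generators of $\cH$. For large $n$ the sets $\iota_w(C)$ and $\iota_w(h(C))$
are close to the segment $x=y=0$, $0\le z\le\frac43$. In particular they lie in
$\Pi\cap B$. The case $h=L$ follows, since $L$ commutes with $\iota_w$.

For $f\in\cF$ and $j\ge0$ we have $f_j=e^{-j}fe^j$, because $f$ is supported in
$(-1,1)$. So $P_{f_j}$ is a word of length $2j+1$ in $P_e$ and $P_f$. Form the same
word in $\bar P_e$ and $\bar P_f$, and conjugate it by the generator that agrees
with $\kappa$. The result has length $O(j)$, and it agrees with $P_{f_j}$ at every
point of $\Pi\cap B$ whose image lies in $B$. The same is true for $\Psi_{f_j}$.
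The case $h=P_f$ now follows from $\iota_wP_f=P_{f_{5n}}\iota_w$.

For large $n$ and $0\le j<n$, induction on $j$ shows that
$\beta^j\iota_w(C\cup h(C))\subset B_{w_{j+1}}$. Indeed, on this set
$|y|\le2^{-n}\cdot O(1)$, while $x$ is within $o(1)$ of $[0,\frac43]$ and $z$ is
within $o(1)$ of $w_{j+1}+[0,\frac13]$. Hence on $C\cup h(C)$ the map
$\beta^n\iota_w$ equals
\[
\iota'_w(x,y,z)=(2^{-7n}x+x_w,\ 2^{-n}y,\ 2^{-8n}z),\qquad
x_w=\sum_{j=1}^n4^{j-n}w_j.
\]
Its image again lies in $\Pi\cap B$. Now $\iota'_w\Psi_f=\Psi_{f_{8n}}\iota'_w$ and
$\iota'_wD=D\iota'_w$. Conjugating by $\beta^n$ settles the cases $h=\Psi_f$ and
$h=D$.
\end{proof}

The lemma says nothing about $k$ away from the sets $\iota_w(C)$, and we will not
need to know anything there.

\medskip
\noindent\textbf{Proof of Proposition~\ref{almost}.}\quad
The group $G(V)$ is generated by maps $hth^{-1}$ with $h\in\cH$ and
$h(B)\subset V$. Apply Lemma~\ref{copy} with $C=B$. Then
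$k'=\bar\iota_w^{\,-1}k\bar\iota_w\in K$ agrees with $h$ on $B$, so
$hth^{-1}=k'tk'^{-1}$. Thus $G(V)\subset K$.

Fix an action $kv=\rho(k)v+b(k)$ of $K$, with $\rho$ orthogonal, and a finite set
$F\subset G(V)$. Let
\[
\lambda=\inf_{v\in E}\sum_{g\in F}\|gv-v\|^2.
\]
We must show that $\lambda=0$. Take $n$ large. For $w\in\{0,1\}^n$ write
$g_w=\bar\iota_wg\bar\iota_w^{\,-1}$ and $G_w=\bar\iota_wG(V)\bar\iota_w^{\,-1}$.
Let $Z_w$ be the centralizer of $G_w$ in $K$. It contains every element of $K$ that
fixes $\iota_w(B)$ pointwise, and in particular it contains $G_{w'}$ for $w'\ne w$.

Consider the affine subspace
\[
A_w=\{(g_wv-v)_{g\in F}: v\in E\}\subset E^F,
\]
and let $\omega_w$ be the point of least norm in its closure. Then
\begin{equation}\label{least}
\|\omega_w\|^2=\lambda\qquad\text{and}\qquad
\sum_{g\in F}\langle b(g_w),\omega_w(g)\rangle=\lambda.
\end{equation}
We make three observations about the components $\omega_w(g)$.
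\begin{description}
\item[(i)] \emph{They are fixed by $\rho(Z_w)$.} For $\zeta\in Z_w$ we have
$\rho(\zeta)(g_wv-v)=g_w(\zeta v)-\zeta v$. So $\rho(\zeta)$ preserves $A_w$, and
it fixes $\omega_w$.
\item[(ii)] \emph{They are orthogonal to every $\rho(G_w)$-invariant vector $u$.}
The function $k\mapsto\langle kv-v,u\rangle$ is a homomorphism on $G_w$, and $G_w$
is perfect.
\item[(iii)] \emph{They are orthogonal to $b(\zeta)$ for $\zeta\in Z_w$.} Let $Q$ be
the orthogonal projection onto the $\rho(Z_w)$-invariant vectors. It commutes with
$\rho(G_w)$. For $k\in G_w$ we have $(\rho(k)-1)b(\zeta)=(\rho(\zeta)-1)b(k)$, and
$Q$ kills the right hand side. So $Qb(\zeta)$ is $\rho(G_w)$-invariant, and the
claim follows from (i) and (ii).
\end{description}
By (i) and (ii), the $2^n$ vectors $\omega_w$ are pairwise orthogonal.

For each $g\in F\subset\cH$ let $k_g$ be given by Lemma~\ref{copy} with $C=B$. For
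every $w$ we can write $k_g=\zeta g_w$, where $\zeta$ fixes $\iota_w(B)$ pointwise.
Then $b(k_g)=b(\zeta)+\rho(\zeta)b(g_w)$. By (i), (iii) and \eqref{least}, the
vector $(b(k_g))_{g\in F}$ has inner product $\lambda$ with each $\omega_w$.
Bessel's inequality gives
\[
2^n\lambda\le\sum_{g\in F}\|b(k_g)\|^2=O(n^2).
\]
Hence $\lambda=0$.\qed

\begin{prop}\label{local}
There is a non-empty open set $O\subset M$ such that $G(O)$ has a fixed point in
every action of $\Gamma$.
\end{prop}

\begin{proof}
Let $S$ be a finite generating set of $K$. Choose a ball $W$ about the origin with
$K\subset G(W)$, and let $O\subset V$ be the open unit ball. Cut off the contact
vector field $-x\partial_x-y\partial_y-2z\partial_z$ near $\overline O$ and far
outside $W$. Its flow carries $\overline W$ into $V$. By Lemma~\ref{dense} there is
$\tau\in G$ that is the identity on $O$ and maps $W$ into $V$.

Put $S_j=\tau^jS\tau^{-j}$. Then $S_1\subset G(V)\subset K$. We claim that there is
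a constant $C$ with the following property. For every action of $K$ and every $v$,
there is $v'$ such that
\begin{equation}\label{halve}
\|v'-v\|\le C\,d_S(v)\qquad\text{and}\qquad d_{S_1}(v')\le\tfrac12d_S(v).
\end{equation}
If not, rescaling gives actions and points $v_m$ with $d_S(v_m)=1$ and
$d_{S_1}>\frac12$ on the ball of radius $m$ about $v_m$. Their ultralimit, based at
the $v_m$, is an action of $K$ on a Hilbert space with $d_{S_1}\ge\frac12$
everywhere. This contradicts Proposition~\ref{almost}.

Now take any action of $\langle K,\tau\rangle$. Apply \eqref{halve} successively to
the actions of $K$ through $k\mapsto\tau^jk\tau^{-j}$. We get points $v_j$ with
\[
d_{S_j}(v_j)\le2^{-j}d_S(v_0),\qquad\|v_{j+1}-v_j\|\le C2^{-j}d_S(v_0).
\]
They converge to a point $v$. An element $g\in G(O)\subset K$ commutes with $\tau$,
so its word length with respect to $S_j$ does not depend on $j$. Hence
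$\|gv_j-v_j\|\to0$ and $gv=v$.

Finally, $\langle K,\tau\rangle\subset G(W')$ for some ball $W'$. By
Lemma~\ref{dense} an element of $G$ moves $W'$ into the image of a chart of $M$.
This embeds $\langle K,\tau\rangle$ in $\Gamma$, and the image of $O$ is the required
set.
\end{proof}

Fix an action of $\Gamma$. For open $U\subset M$ write $\Fix(U)$ for the set of
points fixed by $G(U)$. It is a closed affine subspace of $E$, possibly empty. Call
a compact set $Z\subset M$ \emph{good} if it has a neighborhood $U$ with
$\Fix(U)\ne\emptyset$. By Lemma~\ref{dense}, a compact set that can be moved into
such a $U$ by a contact isotopy is good. So Proposition~\ref{local} shows that
finite sets are good. Compact Legendrian arcs are good too, since they can be shrunk
along themselves.

\begin{lemma}\label{glue}
Let $A\subset M$ be open with $\Fix(A)\ne\emptyset$. Let $U_s$, $1<s<2$, be open sets
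with $\Fix(U_s)\ne\emptyset$ and $\overline U_s\subset U_{s'}$ for $s<s'$. Then there
are $s$ and an open set $\Omega$ with $\Fix(\Omega)\ne\emptyset$ that contains
\begin{description}
\item[(1)] $U_s$ and $A\setminus\overline U_s$;
\item[(2)] every point $q$ for which some $\phi\in\Cont_c(A)_0$ satisfies
$\phi(\overline U_s)\subset\overline U_s$ and $\phi(q)\in U_s$.
\end{description}
\end{lemma}

\begin{proof}
Choose $v_0\in\Fix(A)$. Let $v_s$ be its orthogonal projection to $\Fix(U_s)$, and put
$r(s)=\|v_s-v_0\|^2$. The subspaces decrease, so $\|v_{s'}-v_s\|^2=r(s')-r(s)$ for
$s<s'$. Fix a point $s$ at which the monotone function $r$ is continuous. Let
$\Omega$ be the union of all open sets $O$ with $v_s\in\Fix(O)$. By fragmentation,
$v_s\in\Fix(\Omega)$.

Clearly $U_s\subset\Omega$. The group $G(A\setminus\overline U_s)$ fixes $v_0$. It also
preserves $\Fix(U_s)$, because it commutes with $G(U_s)$. So it fixes $v_s$, which
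proves (1).

For (2), choose a neighborhood $O$ of $q$ with $\phi(\overline O)\subset U_s$, and let
$s'>s$. By Lemma~\ref{dense} there is $\gamma\in G(A)$ with $\gamma(O)\subset U_s$ and
$\gamma(U_s)\subset U_{s'}$. Since $\gamma$ fixes $v_0$, the point $\gamma v_s$ is the
projection of $v_0$ to $\Fix(\gamma(U_s))$, and $\|\gamma v_s-v_0\|^2=r(s)$. That
subspace contains $v_{s'}$, so $\|\gamma v_s-v_{s'}\|^2=r(s')-r(s)$.

If $g\in G(O)$ then $\gamma g\gamma^{-1}$ fixes $v_s$. Therefore
\[
\|gv_s-v_s\|=\|(\gamma g\gamma^{-1})\gamma v_s-\gamma v_s\|
\le2\|\gamma v_s-v_s\|\le4\sqrt{r(s')-r(s)}.
\]
Letting $s'$ decrease to $s$ gives $gv_s=v_s$. Thus $O\subset\Omega$.
\end{proof}

Condition (2) needs a contactomorphism that pushes part of $\partial U_s$ inward and
pushes none of it outward. To have one with small support, we give $U_s$ a special
shape at the relevant places.

\begin{lemma}\label{arc}
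Let $Z$ be good, and let $J$ be a compact Legendrian arc that meets $Z$ exactly in its
two endpoints. Then $Z\cup J$ is good. Consequently every finite Legendrian graph is
good.
\end{lemma}

\begin{proof}
Choose neighborhoods $U$ of $Z$ and $A$ of $J$ with $\Fix(U)$ and $\Fix(A)$ non-empty.
Consider the cylinder
\[
N=\{u^2+v^2\le81,\ |z|\le3\}
\]
with the form $dz+\frac12(u\,dv-v\,du)$. It is crossed from bottom to top by the
Legendrian line $z\mapsto(1,-2z,z)$. Contact dilations centered on this line preserve
it and make $N$ arbitrarily small. By the Legendrian neighborhood theorem we can
therefore embed disjoint copies $N_1,N_2$ of $N$ in $(U\cap A)\setminus Z$, one near
each end of $J$, so that $J\cap N_i$ is this line. We arrange that $z$ increases toward
the middle of $J$, and that the part of $J$ between $N_i$ and the nearby endpoint lies
in $U$.

Let $Z'$ be the union of $Z$ with the two end segments of $J$ that stop at
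$z=-\frac12$. Choose $\epsilon$ so small that the closed $2\epsilon$-neighborhood of
$Z'$ lies in $U$, meets each $N_i$ only where $z<0$, and misses the part of $J$ between
the two points $z=0$. For $1<s<2$ let $U_s$ be the union of the open
$s\epsilon$-neighborhood of $Z'$ with the two cylinders
\[
C_s=\{u^2+v^2<16s^2,\ |z|<s\}\subset N_i.
\]
Then $U_s\subset U$, and $J$ meets $\partial U_s$ only at the two points where $z=s$.

Choose a function $h(z)$ that vanishes for $z\le0$ and has $h'<0$ for $z>0$. Its contact
vector field in $N_i$ is
\[
h(z)\,\partial_z+\tfrac12h'(z)(u\partial_u+v\partial_v).
\]
Cut off the Hamiltonian outside a neighborhood of $\overline C_2$, so that it is
supported in the interior of $N_i$. The time one map $\phi$ lies in $\Cont_c(A)_0$. It
fixes $\overline U_s\setminus\overline C_s$ pointwise, maps $\overline C_s$ into itself,
and moves the top face $z=s$ into $C_s$. So the set $\Omega$ of Lemma~\ref{glue} contains
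$Z\cup J$.

A Legendrian graph is obtained, after subdivision, by attaching such arcs one at a time
to a finite set.
\end{proof}

It remains to cross the Heegaard surface.

\medskip
\noindent\textbf{Theorem~\ref{main}.}\quad\emph{Let $(M,\xi)$ be a closed connected
contact $3$-manifold. Then $\Cont(M,\xi)_0$ contains a simple Kazhdan group $\Gamma$
that is dense in the $C^\infty$ topology.}

\begin{proof}
The countable group $\Gamma=G(M)$ is dense by Lemma~\ref{dense}. Suppose that a normal
subgroup of $\Gamma$ contains a non-trivial element. That element displaces some open
set $O$. Since $G(O)$ is perfect, \eqref{higman} shows that the normal subgroup contains
$G(O)$. The translates of $O$ cover $M$, so by fragmentation it is all of $\Gamma$. Thus
$\Gamma$ is simple.

Fix an action of $\Gamma$, and let $M=H_1\cup_\Sigma H_2$ be as in
Theorem~\ref{giroux}(2). By Lemma~\ref{arc} both $H_1$ and $H_2$ are good. Choose
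neighborhoods $A$ of $H_1$ and $U$ of $H_2$ with $\Fix(A)$ and $\Fix(U)$ non-empty.

Take a contact vector field that is transverse to $\Sigma$ and points into $H_2$. Cut off
its Hamiltonian so that it is supported in $A\cap U$, and let $\phi^s$ be its flow. The
sets $U_s=\phi^{-s}(\operatorname{int}H_2)\subset U$ satisfy the hypotheses of
Lemma~\ref{glue}, and $\phi^1$ maps $\overline U_s$ into $U_s$. So $\Omega$ contains both
$\overline U_s$ and $A\setminus\overline U_s$. Hence $\Omega=M$, and $\Gamma$ has a fixed
point.
\end{proof}

\section{The full group and invariant measures}

A topological group has property~(T) with a \emph{finite Kazhdan set} if there are a
finite subset $S$ and $\epsilon>0$ with the following property: every continuous unitary
representation with an $(S,\epsilon)$-invariant unit vector has a non-zero invariant
vector.

\begin{thm}
If $(M,\xi)$ is a closed connected contact $3$-manifold, then $\Cont(M,\xi)_0$ with the
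$C^\infty$ topology has property~{\rm(T)} with a finite Kazhdan set.
\end{thm}

\begin{proof}
Take a Kazhdan pair $(S,\epsilon)$ for $\Gamma$. In a continuous representation, a vector
fixed by the dense subgroup $\Gamma$ is fixed by the whole group.
\end{proof}

The contact structure in Theorem~\ref{main} cannot be replaced by a contact form. This is
a consequence of the theorem of Lee and Miller, and we include the short deduction.

\begin{prop}\label{measure}
A Kazhdan group of contactomorphisms of a closed connected $3$-manifold that preserves a
Borel probability measure is finite.
\end{prop}

\begin{proof}
We may take the measure to be ergodic. The derivative cocycle preserves $\xi$, so it takes
values in an extension of $SL(2,\R)$ by a solvable group. Cocycles of a Kazhdan group over
such a measure, with values in $SL(2,\R)$ or in an amenable group, are cohomologous into
compact subgroups (\cite{Z1} and Theorem 9.1.1 of \cite{Z2}). Applying these two facts in
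turn gives a measurable invariant Riemannian metric. By Theorem 1.4 of \cite{LM}, a
Kazhdan group of smooth diffeomorphisms that preserves a probability measure and a
measurable metric preserves a smooth metric.

So the closure of the group is a compact Lie group of contactomorphisms. Its isotropy
groups embed in $SO(2)$, so it has dimension at most $4$. Its identity component is
therefore a torus or a central extension of $SO(3)$. Kazhdan subgroups of $SO(3)$ are
finite \cite{Z1}. Hence our group is virtually abelian, and so finite.
\end{proof}

\begin{cor}
Every closed connected orientable $3$-manifold admits a faithful minimal smooth action of
an infinite simple Kazhdan group.
\end{cor}

\begin{proof}
By Martinet's theorem (see Section 4.1 of \cite{Ge}) the manifold has a cooriented contact
structure. Apply Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{KKN}

\bibitem[AL]{AL} E.~Anders\'en and L.~Lempert, \emph{On the group of holomorphic
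automorphisms of $\mathbb C^n$}, Invent. Math. 110 (1992), 371--388.

\bibitem[BHV]{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's
Property (T)}, Cambridge University Press, 2008.

\bibitem[Be]{Be} D.~Bennequin, \emph{Entrelacements et \'equations de Pfaff},
Ast\'erisque 107--108 (1983), 87--161.

\bibitem[Br]{Br} M.~Brin, \emph{Higher dimensional Thompson groups}, Geom. Dedicata 108
(2004), 163--192.

\bibitem[Fi]{Fi} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program},
in Geometry, Rigidity, and Group Actions, University of Chicago Press, 2011;
arXiv:0809.4849.

\bibitem[FM]{FM} D.~Fisher and G.~Margulis, \emph{Almost isometric actions, property (T),
and local rigidity}, Invent. Math. 162 (2005), 19--80.

\bibitem[Ge]{Ge} H.~Geiges, \emph{An Introduction to Contact Topology}, Cambridge
University Press, 2008.

\bibitem[Gi]{Gi} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les
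dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol.~II, 405--414;
arXiv:math/0305129.

\bibitem[Go]{Go} J.~Gonzalo, \emph{Branched covers and contact structures}, Proc. Amer.
Math. Soc. 101 (1987), 347--352.

\bibitem[H]{H} G.~Higman, \emph{On infinite simple permutation groups}, Publ. Math.
Debrecen 3 (1954), 221--226.

\bibitem[KKN]{KKN} M.~Kaluba, D.~Kielak and P.~Nowak, \emph{On property (T) for
$\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\Z)$}, Ann. of Math. 193 (2021), 539--562.

\bibitem[LM]{LM} H.~Lee and N.~Miller, \emph{Groups with Property (T) and the Zimmer
program}, arXiv:2612.17293.

\bibitem[N]{N} A.~Navas, \emph{Actions de groupes de Kazhdan sur le cercle}, Ann. Sci.
\'Ecole Norm. Sup. 35 (2002), 749--758.

\bibitem[O]{O} B.~Ozbagci, \emph{Contact handle decompositions}, Topology Appl. 158 (2011),
718--727.

\bibitem[R]{R} T.~Rybicki, \emph{Commutators of contactomorphisms}, Adv. Math. 225 (2010),
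3291--3326.

\bibitem[Sa]{Sa} K.~Sackel, \emph{Getting a handle on contact manifolds}, arXiv:1905.11965.

\bibitem[SS]{SS} R.~Sauer and E.~Schesler, with an appendix by F.~Fournier-Facio,
\emph{Higher Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem[Sh]{Sh} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices},
Invent. Math. 141 (2000), 1--54.

\bibitem[Z1]{Z1} R.~Zimmer, \emph{Kazhdan groups acting on compact manifolds}, Invent. Math.
75 (1984), 425--436.

\bibitem[Z2]{Z2} R.~Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
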